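\documentclass[10pt, reqno]{amsart}

\usepackage{amsmath, amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Soliton resolution for CCM on a nonzero background]{Soliton resolution for the defocusing continuum Calogero--Moser model on a nonzero background}
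\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite-energy solution of the defocusing continuum Calogero--Moser model with $|q|\to1$ at spatial infinity resolves into dark solitons and radiation, strongly in the energy topology. No smallness, decay, chirality, or spectral hypothesis is imposed, and there may be infinitely many solitons. The proof uses the Galilean identity for the model to realize the Lax propagator as a wave operator for a pair of Stark Hamiltonians.
\end{abstract}

\maketitle

\section{Introduction}

The defocusing continuum Calogero--Moser model
\begin{equation}\label{CCM}\tag{CCM}
i\tfrac{d}{dt}q=-q''-2iq\,C_+\big(|q|^2\big)'
\end{equation}
is a completely integrable equation that was derived by Pelinovsky \cite{Pel} for the envelope of internal waves in a deep fluid. Here $C_\pm$ restrict a function to its positive and negative frequencies; we also write $D=-i\partial_x$. We study \eqref{CCM} on a nonzero background: $|q|\to1$ as $|x|\to\infty$. In this regime the equation has dark solitons \cite{Pel,Mat}, namely $Q_\lambda(x-2\lambda t)$ with $0<\lambda<1$ and
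\begin{equation}\label{Q}
Q_\lambda(x)=\frac{x+ia}{x+ib},\qquad b=\frac1{2\lambda(1-\lambda)},\qquad a=(2\lambda-1)b.
\end{equation}

The conserved energy is
\[
E(q)=\|m_q\|_{L^2}^2,\qtq{where} m_q:=Dq+qC_+\big(|q|^2-1\big).
\]
For example, $m_{Q_\lambda}=-i/(x+ib)$ and $E(Q_\lambda)=2\pi\lambda(1-\lambda)$. The energy space and its metric are
\begin{gather*}
\E=\{q\in H^1_{\mathrm{loc}}(\R):\ q'\in L^2,\ |q|^2-1\in L^2\},\\
d(q,\tilde q)=|q(0)-\tilde q(0)|+\|q'-\tilde q'\|_{L^2}+\big\||q|^2-|\tilde q|^2\big\|_{L^2}.
\end{gather*}
The Lax pair \cite{GL,KLV,Chen1} is
\begin{equation}\label{LP}
L_q=D+qC_+\bar q\qtq{and}P_q=i\partial^2-2q\partial C_+\bar q .
\end{equation}
Much of the literature treats \emph{chiral} solutions, meaning those with no negative frequencies. We make no such assumption, so these operators act on all of $L^2(\R)$.

On a zero background, the long-time behavior of chiral solutions is well understood. Killip, Laurens, and Vi\c{s}an \cite{KLV} proved global well-posedness in $L^2_+=C_+L^2$ by means of an explicit formula modeled on that of G\'erard \cite{Ger}. With this formula, Chen showed that nothing but radiation survives:

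\begin{theorem}[Scattering on a zero background, \cite{Chen2}]
For every solution of \eqref{CCM} with data in $L^2_+$, there exist $q^\pm\in L^2_+$ such that $\|q(t)-e^{it\Delta}q^\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{theorem}

Hadama \cite{Had} proved small-mass scattering without using integrability. Killip, Laurens, Murphy, and Vi\c{s}an \cite{KLMV} obtained pointwise decay and a rate of scattering for small localized data. For the focusing model on a zero background, soliton resolution was proved by Kim and Kwon \cite{KK}, who assume weighted bounds for global solutions, and by Tian and Zhang \cite{TZ} under spectral and dynamical hypotheses. For the Benjamin--Ono equation with localized data, it is due to Gassot, G\'erard, and Miller \cite{GGM}.

Far less is known on a nonzero background. Multisoliton formulas and a formal inverse scattering theory appear in \cite{PG,Mat,Mat2}, and Sun \cite{Sun} has analyzed pure dark multisolitons of the focusing model. The Cauchy problem was solved by Chen (see also \cite{ABIK}):

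\begin{theorem}[Global well-posedness, \cite{Chen1}]\label{T:Chen}
Let $\E^2=\{q\in\E:q''\in L^2\}$, with metric $d(q,\tilde q)+\|q-\tilde q\|_{L^\infty}+\|q''-\tilde q''\|_{L^2}$. For each $q_0\in\E^2$ there is a unique solution $q\in C(\R;\E^2)$ of \eqref{CCM} with $q(0)=q_0$. It conserves $E$ and satisfies
\[
\tfrac{d}{dt}L_q=[B_q,L_q],\qtq{where}B_q=q'C_+\bar q-qC_+\bar q'+i(qC_+\bar q)^2 .
\]
\end{theorem}

In \cite{Chen1}, the long-time dynamics of these solutions, the classification of traveling waves, and the question of stability are listed as open problems. We determine the long-time dynamics on the whole energy space and deduce answers to the other two. For data in $\E$, \emph{the solution} refers to the unique continuous extension of Chen's flow, which is constructed in Proposition~\ref{P:U}.

To describe the radiation, put $q=e^v$ and linearize at $v=0$. Then $\bar qm_q$ becomes
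\begin{equation}\label{vp}
p=Dv+2C_+\Re v,
\end{equation}
and the linearization of \eqref{CCM} becomes
\[
i\partial_tp=\omega(D)p,\qquad \omega(\xi)=\xi^2+2\max(\xi,0).
\]
Each $p\in L^2$ arises from a function $v$ with $v',\Re v\in L^2$, which is unique up to an imaginary constant; see \eqref{Sigma}. The group velocities of the radiation fill $(-\infty,0)\cup(2,\infty)$, and the soliton velocities fill the gap $(0,2)$.

\begin{theorem}[Soliton resolution]\label{T}
Let $q(t)$ be the solution of \eqref{CCM} with data $q_0\in\E$, and let $\{\lambda_j\}_{j=1}^J$, $0\le J\le\infty$, be the eigenvalues of $L_{q_0}$ in $(0,1)$. There exist $x_j\in\R$ and $g^\pm\in L^2(\R)$ with
\begin{equation}\label{trace}
E(q_0)=\sum_j2\pi\lambda_j(1-\lambda_j)+\|g^\pm\|_{L^2}^2
\end{equation}
such that the following hold as $t\to\pm\infty$. Set $Q_j(t,x)=Q_{\lambda_j}(x-2\lambda_jt-x_j)$ and $w_0(x)=q_0(x)\exp\big(i\int_0^x(|q_0|^2-1)\big)$, and let $v(t)$ correspond via \eqref{vp} to
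\begin{equation}\label{prad}
p^{\mathrm{lin}}(t,x)=\ol{q_0(x)}\,\big[e^{-it\omega(D)}C_-g^\pm\big](x)+\ol{w_0(x-2t)}\,\big[e^{-it\omega(D)}C_+g^\pm\big](x).
\end{equation}
\begin{itemize}
\item[(i)] For each $j$ there are real phases $\gamma_j(t)$ such that
\[
e^{-i\gamma_j(t)}q(t,\cdot+2\lambda_jt+x_j)\to Q_{\lambda_j}\quad\text{in }H^1_{\mathrm{loc}}.
\]
\item[(ii)] We have $\|\Re v(t)\|_{L^\infty}\to0$, and there are integers $N(t)\to J$ such that
\begin{gather*}
\Big\||q(t)|^2-1-\sum_{j\le N(t)}\big(|Q_j|^2-1\big)-2\Re v\Big\|_{H^1}\to0,\\
\Big\|\ol{q(t)}q'(t)-\sum_{j\le N(t)}\ol{Q_j}Q_j'-v'\Big\|_{L^2}\to0.
\end{gather*}
\item[(iii)] There is a real phase $\Theta(t,x)$ with $\|\Theta'(t)\|_{L^2}\to0$ such that
\[
\Big\|q(t)-e^{i\Theta(t)}\,e^{v(t)}\prod_{j\le N(t)}Q_j(t)\Big\|_{H^1}\to0.
\]
\end{itemize}
\end{theorem}

The same $\lambda_j$ and $x_j$ serve in both time directions, so the solitons suffer no shift in position, from one another or from the radiation. The $x_j$ are given in Lemma~\ref{L:eig}, and infinitely many solitons do occur (Remark~\ref{R:inf}). The phase $\Theta$ carries no energy in the limit and is absent from (ii).

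The factors $\bar q_0$ and $\bar w_0$ in \eqref{prad} are long-range corrections, read off from the initial data. If $q_0$ and $w_0$ have limits at $\pm\infty$, these factors can be absorbed into $g^\pm$, and the scattering is unmodified. As the theorem assumes only finite energy, it gives no rate of convergence.

\begin{corollary}[Traveling waves and asymptotic stability]\label{C}\leavevmode
\begin{itemize}
\item[(i)] If a solution in $\E$ has the form $e^{i\gamma(t)}q_0(x-ct)$, then either $q_0$ is constant, or $0<c<2$ and $q_0$ is a translate of $Q_{c/2}$ times a constant phase.
\item[(ii)] Let $q_*\in\E$ be a pure $J$-soliton, that is, $J<\infty$ and $g^\pm=0$ in Theorem~\ref{T}. As $q_0\to q_*$ in $\E$, the resolution of the solution with data $q_0$ contains $J$ solitons whose velocities converge to those of $q_*$, while the total energy of the other solitons and the radiation tends to zero.
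\end{itemize}
\end{corollary}

The starting point of the proof is the Galilean identity of \cite{KLMV}. If $U(t)$ is the propagator generated by $P_{q(t)}$, this takes the form
\[
U(t)^*\,x\,U(t)=x+2tL_{q_0},
\]
an infinite-dimensional version of the projection method of Olshanetsky and Perelomov \cite{OP}. As in \cite{GGM,Chen2}, we split the solution according to the spectrum of $L_{q_0}$. Those works rely on an explicit formula in the Hardy space and on a distorted Fourier transform. Our solutions are neither chiral nor square integrable, and we use three different arguments.

First, we show that $U(t)^*e^{it\Delta}$ is exactly the wave operator for the Stark Hamiltonians $L_{q_0}+\frac x{2t}$ and $D+\frac x{2t}$. Sending $t\to\infty$ switches off the field, and a trace-class estimate that is uniform in the field gives scattering. Second, a trace argument excludes singular continuous spectrum, with no decay assumption. Third, the Galilean identity applied to an eigenfunction yields both compactness and an algebraic relation that forces the limiting profile to be $Q_\lambda$.

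Section~\ref{S:2} collects notation and commutator identities. In Section~\ref{S:3} we construct the flow on $\E$ and prove the formula for $U(t)$. Sections~\ref{S:4} and~\ref{S:5} treat the solitons and the radiation, respectively. The proof of Theorem~\ref{T} is completed in Section~\ref{S:6}.

\section{Notation and preliminaries}\label{S:2}

We write $\|\cdot\|$ for the $L^2$ norm, $\langle f,g\rangle=\int f\bar g$, and $|f\rangle\langle g|$ for the operator $k\mapsto\langle k,g\rangle f$. The Schwartz class is $\Sw$, and $L^2_\pm=C_\pm L^2$. The Fourier transform is unitary, so that
\begin{equation}\label{Fr}
e^{it\Delta}h=(2it)^{-\frac12}e^{\frac{ix^2}{4t}}\,\hat h\big(\tfrac x{2t}\big)+o(1)\quad\text{in $L^2$ as }t\to\infty.
\end{equation}
The Hilbert transform is $\HH=-i\sgn D$. Thus $C_+=\frac12(1+i\HH)$, and $\int f'\,\HH f=-\||D|^{1/2}f\|^2$ for real $f\in H^1$. For $q\in\E$ we put
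\[
\sigma=|q|^2-1,\qquad\sigma_\pm=C_\pm\sigma,\qquad V_q=qC_+\bar q.
\]
As $|q|-1\in H^1$, the function $q$ is bounded. Hence $V_q$ is bounded and nonnegative, and $L_q$ is self-adjoint on $H^1$. Implicit constants may depend on the energy.

We often use the following fact: if self-adjoint operators converge on a common core, then bounded continuous functions of them converge strongly \cite[Theorems VIII.20 and VIII.25]{RS1}.

Write $q_n\wto q$ if $\sup E(q_n)<\infty$ and $q_n\to q$ locally uniformly.

\begin{lemma}\label{L:E}
There is an increasing function $C$ such that
\begin{equation}\label{coer}
\|q'\|+\|\sigma\|_{H^1}\le C(E(q))\sqrt{E(q)}\qtq{for all}q\in\E.
\end{equation}
Every sequence of bounded energy has a subsequence with $q_n\wto q\in\E$. In that case $\sigma_n\wto\sigma$ in $H^1$, $m_{q_n}\wto m_q$ in $L^2$, and $V_{q_n}\to V_q$ strongly. If also $m_{q_n}\to m_q$ in norm, then $q_n\to q$ in $\E$.
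\end{lemma}

\begin{proof}
Following \cite{Chen1}, set $u=q\exp(\frac i2\int_0^x\sigma)$. Using $\int\sigma(\HH\sigma)^2=\frac13\int\sigma^3$, we find
\[
E(q)=\|u'-\tfrac12u\HH\sigma\|^2=\|u'\|^2+\tfrac12\||D|^{\frac12}\sigma\|^2+\tfrac16\|\sigma\|^2+\tfrac1{12}\|q\sigma\|^2 .
\]
Now $\|\sigma\|_{L^\infty}^2\le\|\sigma\|\|\sigma'\|$, $\|\sigma'\|\le2\|q\|_{L^\infty}\|u'\|$, and $Dq=m_q-q\sigma_+$. These give \eqref{coer}, and the statements on weak limits follow. All four terms above are weakly lower semicontinuous. So if $m_{q_n}\to m_q$, then $\|\sigma_n\|\to\|\sigma\|$. Hence $\sigma_n$, and then $Dq_n$, converge in $L^2$.
\end{proof}

Neither $q$ nor $x$ is square integrable, so we regularize them, as in \cite{Chen1}, using
\[
\theta_R=(1+ix/R)^{-1}\in L^2_-\qtq{and}x_R=x\theta_R,\qquad R\ge1.
\]
Since $C_+\theta_R=0$, $C_+\bar\theta_R=\bar\theta_R$, and $\|\theta_R'\|\to0$, we have
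\begin{equation}\label{Lq}
L_q(\theta_Rq)\to m_q\qtq{and}(L_q-1)(\bar\theta_Rq)\to m_q\quad\text{in $L^2$ as }R\to\infty.
\end{equation}
The kernel of $C_+$ is $\frac i{2\pi}(x-y+i0)^{-1}$, and $x_R-y_R=(x-y)\theta_R(x)\theta_R(y)$. Therefore
\begin{equation}\label{comm}
[x_R,L_q]=i\theta_R^2+\tfrac i{2\pi}|\theta_Rq\rangle\langle\bar\theta_Rq|\qtq{and}[x_R,P_q]=2\theta_RL_q\theta_R .
\end{equation}

Functions of $L_q$ do not preserve spatial decay. The next lemma shows that the tail they create is a multiple of $q/x$.

\begin{lemma}\label{L:chi}
Let $q\in\E$, $L=L_q$, and $\chi'\in C_c^\infty(\R)$. There exist $f_1,f_2\in L^2$, $c_0\in\C$, and a trace-class operator $K$ such that for all $k\in\Sw$,
\[
x\chi(L)k=\chi(L)xk+i\chi'(L)k+\big(\langle k,f_1\rangle+c_0\langle k,q\rangle\big)q+\langle k,q\rangle f_2+Kk .
\]
\end{lemma}

\begin{proof}
Write $\chi(\lambda)=\chi(0)+\int(e^{is\lambda}-1)\nu(s)\frac{ds}s$ with $\nu\in\Sw$. By \eqref{comm},
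\[
[x_R,e^{isL}]=-\int_0^se^{i(s-r)L}\big(\theta_R^2+\tfrac1{2\pi}|\theta_Rq\rangle\langle\bar\theta_Rq|\big)e^{irL}\,dr .
\]
By \eqref{Lq}, the functions $(e^{irL}-1)\theta_Rq$ and $(e^{ir(L-1)}-1)\bar\theta_Rq$ are $O(|r|)$ in $L^2$, uniformly in $R$. As $R\to\infty$ they converge in $L^2$, say to $\alpha_r$ and $\beta_r$. So for $k,k'\in\Sw$,
\[
\langle[x_R,e^{isL}]k,k'\rangle\to-s\langle e^{isL}k,k'\rangle-\tfrac1{2\pi}\int_0^se^{ir}\langle k,q+\beta_{-r}\rangle\langle q+\alpha_{s-r},k'\rangle\,dr,
\]
with the uniform bound $O(|s|+|s|^3)$. Integrate against $\nu(s)\frac{ds}{s}$. The first term gives $i\chi'(L)$. Expanding the second gives the remaining terms, with $K$ an absolutely convergent integral of rank-one operators.
\end{proof}

We turn to the linear problem \eqref{vp}. Its imaginary part reads $(\partial-\HH)\Re v=-\Im p$, and $\partial-\HH$ has symbol $i(\xi+\sgn\xi)$. Hence
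\begin{equation}\label{Sigma}
2\Re v=\Sigma p:=-2(\partial-\HH)^{-1}\Im p\qtq{and}v'=i(p-C_+\Sigma p).
\end{equation}
The real-linear map $\Sigma:L^2\to H^1$ is bounded, and
\begin{equation}\label{Sigma+}
C_+\Sigma p=(1+D)^{-1}C_+p-\ol{(1-D)^{-1}C_-p}.
\end{equation}

By a \emph{free wave} we mean $f(t)=e^{-it\omega(D)}g$ with $g\in L^2$. By dispersion and density, $\|f(t)\|_{L^2(I)}\to0$ uniformly over unit intervals $I$. We call $\bb(t)$ \emph{slow} if $\|\bb(t)\|_{L^\infty}+\|\bb'(t)\|$ is bounded for $t\ge1$. For $k\in\Sw$, the bound $\|\bb(\cdot-y)-\bb\|\le|y|\|\bb'\|$ gives
\begin{equation}\label{slow0}
\|k*(\bb f)-\bb\,(k*f)\|_{L^r}\lesssim_k\|\bb'\|\,\|f\|_{L^s}\qtq{for}(r,s)=(2,\infty)\text{ or }(1,2).
\end{equation}

\begin{lemma}\label{L:slow}
If $\bb$ is slow, $f$ is a free wave, and $F$ is bounded and smooth on $\R\setminus\{0\}$, then $\|F(D)(\bb f)-\bb F(D)f\|\to0$ as $t\to\infty$.
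\end{lemma}

\begin{proof}
By density we may assume $\hat g\in C_c^\infty(\R\setminus\{0\})$, so that $\|f\|_{L^\infty}\lesssim t^{-1/2}$. Choose $\chi\in C_c^\infty(\R\setminus\{0\})$ with $\chi(D)f=f$, and apply \eqref{slow0} to the kernels of $\chi(D)$ and $(F\chi)(D)$.
\end{proof}

\section{The Galilean identity and an explicit formula}\label{S:3}

Whenever a solution is under discussion, we write $L=L_{q_0}$, $V=V_{q_0}$, and $m=m_{q_0}$. The operator $x+2tL$ is a bounded perturbation of $x+2tD=e^{-it\Delta}xe^{it\Delta}$, so it is essentially self-adjoint on $\Sw$. We denote its closure by $A_t$.

\begin{proposition}\label{P:U}
The flow of Theorem~\ref{T:Chen} extends uniquely to a continuous map $\R\times\E\to\E$, whose trajectories solve \eqref{CCM} in the sense of distributions. For each trajectory there are unitary operators $U(t)$ on $L^2$ such that
\begin{gather}
L_{q(t)}=U(t)LU(t)^*\qtq{and}m_{q(t)}=U(t)m,\label{U1}\\
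U(t)^*xU(t)=A_t,\label{U2}\\
\|\theta_Rq(t)-U(t)\theta_Rq_0\|\lesssim|t|/R,\label{U3}\\
U(t)^*h=\lim_{\xi\to+\infty}e^{i\xi A_t}e^{-it\Delta}e^{-i\xi x}h\qtq{for all}h\in L^2.\label{U4}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: data in $\E^2$.} The operator $B_{q(t)}$ is skew-adjoint, and it is bounded and norm continuous in $t$ on both $L^2$ and $H^1$. Solve $\frac d{dt}\tilde U=B_{q(t)}\tilde U$ with $\tilde U(0)=1$, and put $U(t)=\tilde U(t)e^{-itL^2}$. The Lax equation gives the first identity in \eqref{U1}. As $P_q=B_q-iL_q^2$ and $L_q^2$ has domain $H^2$, the family $U(t)$ preserves $H^2$ and is the propagator of $\partial_t\psi=P_{q(t)}\psi$.

For $f\in\Sw$, \eqref{comm} gives
\[
U(t)^*x_RU(t)f=x_Rf+2\int_0^tU(s)^*\theta_RL_{q(s)}\theta_RU(s)f\,ds.
\]
The right side tends to $(x+2tL)f$ as $R\to\infty$. Since $\Sw$ is a core for $A_t$, this proves \eqref{U2}.

Using $C_+\theta_R=0$, we compute
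\[
(\partial_t-P_q)(\theta_Rq)=i\big\{2(D\theta_R)Dq+(D^2\theta_R)q+2q[DC_+,\theta_R]\sigma\big\}.
\]
This is $O(1/R)$ in $L^2$, because the commutator has norm $\lesssim\|\xi\hat\theta_R\|_{L^1}\lesssim1/R$. Duhamel's formula gives \eqref{U3}. Consequently, for $f\in H^1$,
\[
\langle L_{q(t)}\theta_Rq(t),U(t)f\rangle=\langle\theta_Rq(t),U(t)Lf\rangle=\langle L\theta_Rq_0,f\rangle+O(1/R),
\]
and \eqref{Lq} yields the second identity in \eqref{U1}.

For \eqref{U4} we may assume $\hat h\in C_c^\infty$. Put $k_\xi=e^{-it\Delta}e^{-i\xi x}h$. For large $\xi$, its frequencies lie in $(-\infty,-\xi/2]$. Thus $C_+(\bar q\,e^{is\Delta}k_\xi)$ involves only frequencies of $q$ below $-\xi/2$, and these are larger in modulus than the output frequency. By \eqref{U2} and Duhamel's formula,
\[
\|e^{i\xi A_t}k_\xi-U(t)^*h\|=\|(U(t)-e^{it\Delta})k_\xi\|\lesssim\|\hat h\|_{L^1}\Big|\int_0^t\|\one_{\le-\xi/2}(D)q'(s)\|\,ds\Big|\to0 .
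\]

We also need a rate. We have $\frac d{d\xi}e^{i\xi A_t}k_\xi=2ite^{i\xi A_t}Vk_\xi$ and $|k_\xi(x)|=|k_0(x-2t\xi)|$. Put $q^N=\one_{\le-N/2}(D)q_0$, so that $\|q^N\|\lesssim1/N$. For $N$ large, depending only on $h$,
\[
|t|\int_N^{2N}\|Vk_\xi\|\,d\xi\lesssim|t|\int_N^{2N}\|\ol{q^N}k_\xi\|\,d\xi\lesssim|t|^{\frac12}N^{\frac12}\|q^N\|\|h\|\lesssim|t|^{\frac12}N^{-\frac12}\|h\|.
\]
Summing dyadically, we see that the convergence in \eqref{U4} is uniform for bounded times and energies.

\emph{Step 2: data in $\E$.} Suppose $q_n\in\E^2$, $q_n\wto q_0$, and $t_n\to t$. Let $U_n$ be the corresponding propagators. For fixed $\xi$, the operators on the right of \eqref{U4} converge strongly, by Lemma~\ref{L:E}. By the uniformity just proved, $U_n(t_n)^*$ converges strongly to an isometry $U(t)^*$ given by \eqref{U4}.

Now let $q_n\to q_0$ in $\E$; mollification shows that such $q_n\in\E^2$ exist. Pass to a subsequence with $q_n(t_n)\wto q_*$. The operator $U_n(t_n)$ is the adjoint of the propagator over time $-t_n$ for the data $q_n(t_n)$. By the previous paragraph, it too converges strongly. Hence $U(t)$ is unitary and $U_n(t_n)\to U(t)$ strongly.

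It follows that $m_{q_n(t_n)}=U_n(t_n)m_{q_n}$ converges in norm. By Lemma~\ref{L:E}, $q_n(t_n)\to q_*$ in $\E$. Properties \eqref{U1}--\eqref{U3} pass to the limit with $q(t):=q_*$, and \eqref{U3} determines $q_*$ uniquely. Thus the limit does not depend on the sequences chosen. This gives the continuous extension, and the equation passes to the limit as well.
\end{proof}

Dividing \eqref{U2} by $2t$ shows that the spectral parameter is half the velocity: for bounded continuous $F$,
\begin{equation}\label{vel}
U(t)^*F\big(\tfrac x{2t}\big)U(t)=F\big(L+\tfrac x{2t}\big)\to F(L)\quad\text{strongly as }t\to\infty.
\end{equation}
The Galilean identity also applies to functions with tails.

\begin{lemma}\label{L:tail}
If $\phi\in H^1$ and $x\phi=cq_0+\eta$ with $c\in\C$ and $\eta\in L^2$, then
\[
xU(t)\phi=c\,q(t)+U(t)(\eta+2tL\phi).
\]
\end{lemma}

\begin{proof}
Let $\psi\in\Sw$ and $U=U(t)$. By \eqref{U2}, $U\psi$ lies in the domain of $x$, and so in $L^1$. Then \eqref{U3} gives $\langle q(t),U\psi\rangle=\langle q_0,\psi\rangle$. Hence
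\[
\langle U\phi,xU\psi\rangle=\langle\phi,(x+2tL)\psi\rangle=\langle cq(t)+U(\eta+2tL\phi),U\psi\rangle .
\]
Both ends are continuous in $U\psi$ for the graph norm of $x$, and $U\Sw$ is a core for $x$.
\end{proof}

The next symmetry exchanges left-moving and right-moving radiation. It combines a reflection with a gauge transformation of the kind used in \cite{GL,Chen1}.

\begin{lemma}\label{L:sym}
Let $\tilde q(t)$ be the solution with data $w_0(-x)$. For each $t$ there is a real primitive $\Gamma$ of $\sigma(t)$ such that the map $[\mathcal Rf](x)=(e^{i\Gamma}f)(2t-x)$ satisfies
\[
\tilde q(t)=\mathcal Rq(t),\qquad m_{\tilde q(t)}=-\mathcal Rm_{q(t)},\qquad L_{\tilde q(t)}=1-\mathcal RL_{q(t)}\mathcal R^* .
\]
\end{lemma}

\begin{proof}
With $w=e^{i\Gamma}q$, we have $e^{i\Gamma}m_q=Dw-w\sigma_-$ and $e^{i\Gamma}L_qe^{-i\Gamma}=D+1-wC_-\bar w$. So the first identity implies the other two.

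The map $q_0\mapsto w_0$ is continuous on $\E$, so it suffices to prove the first identity for $q_0\in\E^2$. In that case $\partial_t\sigma=-j'$, where $j=2\Im(\bar qq')+|q|^4-1\in C_tH^1$. Define $\Gamma$ by $\Gamma'=\sigma$, $\partial_t\Gamma=-j$, and $\Gamma(0,0)=0$. Then $w\in C(\R;\E^2)$. Using $D\sigma+2\Im(\bar qq')=2\bar qDq$, one finds
\[
i\partial_tw=D^2w+2Dw-2wD\sigma_- .
\]
Thus $w(t,2t-x)$ solves \eqref{CCM}, and it equals $\tilde q$ by uniqueness.
\end{proof}

\section{The spectrum and the solitons}\label{S:4}

\begin{proposition}\label{P:spec}
Let $q\in\E$, and let $\mu$ be the spectral measure of $L=L_q$ for the vector $m=m_q$. The spectrum of $L$ in $(0,1)$ consists of isolated simple eigenvalues $\lambda_j$, and
\[
\mu(\{\lambda_j\})=2\pi\lambda_j(1-\lambda_j).
\]
On $\R\setminus(0,1)$, the measure $\mu$ is absolutely continuous.
\end{proposition}

\begin{proof}
\emph{Essential spectrum.} Suppose $\lambda\in(0,1)$, $\|f_n\|=1$, $f_n\wto0$, and $(L-\lambda)f_n\to0$. Then $f_n$ and $g_n=\bar qf_n$ tend weakly to zero in $H^1$. Hence $\|g_n\|\to1$ and
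\[
(D+C_+-\lambda)g_n=\bar q(L-\lambda)f_n+(D\bar q)f_n-\sigma C_+g_n\to0 .
\]
This is impossible, because $D+C_+$ has no spectrum in $(0,1)$.

\emph{Eigenvalues.} Let $L\phi=\lambda\phi$. By \eqref{Lq},
\begin{equation}\label{pair}
\lambda\langle\phi,\theta_Rq\rangle\to\langle\phi,m\rangle\qtq{and}(\lambda-1)\langle\phi,\bar\theta_Rq\rangle\to\langle\phi,m\rangle .
\end{equation}
So $\mu$ has no atom at $0$ or $1$. For other $\lambda$, insert \eqref{comm} into $\langle[x_R,L]\phi,\phi\rangle=0$ and let $R\to\infty$. This yields the following analogue of Wu's identity \cite{Wu}:
\[
|\langle\phi,m\rangle|^2=2\pi\lambda(1-\lambda)\|\phi\|^2 .
\]
Thus $\lambda\in(0,1)$, the eigenvalue is simple, and $\mu(\{\lambda\})$ is as claimed.

\emph{Singular continuous spectrum.} Let $S\subset\R\setminus\{0,1\}$ be a compact null set, and let $\mathcal K$ be the cyclic subspace generated by $f=\one_S(L)m$. It suffices to show that $\dim\mathcal K<\infty$. We use finite-rank projections that almost commute with $L$, as in \cite{Voi}.

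Cover $S$ by finitely many disjoint intervals $I_k$ of total length at most $1/n$. Normalize the nonzero vectors $\one_{I_k}(L)f$ to get an orthonormal family $u_k$, and put $\Pi_n=\sum_k|u_k\rangle\langle u_k|$. Then $\Pi_n$ converges strongly to the projection $\Pi$ onto $\mathcal K$. Since $\|(L-\lambda)u_k\|\le|I_k|$ for $\lambda\in I_k$, any bounded Lipschitz function $F$ satisfies
\[
\sum_k\big|\langle[F,L]u_k,u_k\rangle\big|\le\tfrac2n\|F\|_{L^\infty}.
\]
We take $F=R\arctan(x/R)=\int_R^\infty\Re(x_r)\,\frac{R\,dr}{r^2}$. Averaging \eqref{comm} gives
\[
-i\sum_k\langle[F,L]u_k,u_k\rangle=\tr(\Pi_nF')+\tfrac1{2\pi}\int_R^\infty\Re\langle\Pi_n\theta_rq,\bar\theta_rq\rangle\,\tfrac{R\,dr}{r^2}.
\]
By \eqref{Lq}, $\one_S(L)\theta_rq$ and $\one_S(L)\bar\theta_rq$ are bounded in $L^2$, uniformly for $r\ge1$. So the integral is bounded by a constant $C_S$ independent of $n$ and $R$. Letting $n\to\infty$ and using Fatou's lemma, we get $\tr(\Pi F')\le C_S$. Finally, $F'=(1+x^2/R^2)^{-1}$ increases to $1$ as $R\to\infty$, and so $\dim\mathcal K\le C_S$.
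\end{proof}

\begin{remark}\label{R:inf}
Let $\rho=1-\frac12\langle x\rangle^{-3/4}$ and $q=\exp(C_+\log\rho)\in\E$. Then $L^2_+$ reduces $L_q$, and for nonzero $f\in H^1\cap L^2_+$,
\[
0<\langle L_qf,f\rangle\le\|f\|^2+\langle Df,f\rangle-\tfrac12\int\langle x\rangle^{-\frac34}|f|^2.
\]
After a large dilation, the last term outweighs $\langle Df,f\rangle$ on any given finite-dimensional space of such $f$. By the min-max principle, $L_q$ has infinitely many eigenvalues in $(0,1)$.
\end{remark}

\begin{lemma}\label{L:eig}
Let $\lambda\in(0,1)$ be an eigenvalue of $L_q$, let $\phi=\one_{\{\lambda\}}(L_q)m_q$, and let $a$ be as in \eqref{Q}. Then the limit
\[
x_\lambda=\|\phi\|^{-2}\lim_{R\to\infty}\int x\,|\theta_R\phi|^2\,dx
\]
exists, and $(x-x_\lambda+ia)\phi=-iq+\eta$ for some $\eta\in L^2$ orthogonal to $\phi$.
\end{lemma}

\begin{proof}
As $\lambda$ is isolated and simple, $\phi=\chi(L_q)k$ for some $\chi\in C_c^\infty$ and $k\in\Sw$. By Lemma~\ref{L:chi}, $x\phi=cq+\zeta\phi+\eta$ with $c,\zeta\in\C$ and $\eta\perp\phi$. By \eqref{pair},
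\[
\langle\phi,\theta_Rq\rangle\to2\pi(1-\lambda)\qtq{and}\langle\phi,\bar\theta_Rq\rangle\to-2\pi\lambda.
\]
The difference of the left sides is $\frac{2i}R\int|\theta_R|^2\bar q\,x\phi$, which tends to $2\pi ic$. So $c=-i$. Their average is $\int|\theta_R|^2\bar q\phi$, which therefore tends to $\pi(1-2\lambda)$. It follows that
\[
\int x|\theta_R\phi|^2\,dx\to-i\pi(1-2\lambda)+\zeta\|\phi\|^2 .
\]
The left side is real and $\|\phi\|^2=2\pi\lambda(1-\lambda)$. Thus $\zeta=x_\lambda-ia$.
\end{proof}

\begin{lemma}[Rigidity]\label{L:rigid}
Let $q\in\E$, $m=m_q$, and $\lambda\in(0,1)$. If $L_qm=\lambda m$ and $(x+ia)m=-iq$, then $q=e^{i\gamma}Q_\lambda$ for some $\gamma\in\R$.
\end{lemma}

\begin{proof}
Put $n=|m|^2\in H^1$. Proposition~\ref{P:spec} gives $\int n=\pi/b$, and Lemma~\ref{L:eig} gives $\int|\theta_R|^2xn\to0$. Substituting $q=i(x+ia)m$ into $m=Dq+q\sigma_+$ yields
\begin{equation}\label{ode}
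Dm=-\sigma_+m,\qtq{and hence}n'=n\,\HH\sigma .
\end{equation}
Since $b^2-a^2=2b$, the function $\tau:=(x^2+b^2)n-1=\sigma+2bn$ lies in $H^1$. Moreover,
\[
\nu:=\frac{\tau}{x^2+b^2}=n-\frac1{x^2+b^2}\qtq{satisfies}\int\nu=\int x\nu=0 .
\]
These vanishing moments give $\HH\tau=(x^2+b^2)\HH\nu$. As $\HH\frac b{x^2+b^2}=\frac x{x^2+b^2}$, we deduce
\[
(x^2+b^2)\HH\sigma=(x^2+a^2)\HH\tau-2x.
\]
Then \eqref{ode} becomes $\tau'=(x^2+a^2)n\,\HH\tau=|q|^2\,\HH\tau$. Pairing with $\HH\tau$ gives
\[
-\||D|^{\frac12}\tau\|^2=\|q\,\HH\tau\|^2,
\]
so $\tau=0$. Hence $\sigma=-2b/(x^2+b^2)$ and $\sigma_+=-i/(x+ib)$. By \eqref{ode}, $m=-ie^{i\gamma}/(x+ib)$.
\end{proof}

We return to the solution $q(t)$. Let $\phi_j=\one_{\{\lambda_j\}}(L)m$, let $x_j=x_{\lambda_j}$, and put
\[
\phi_j(t)=U(t)\phi_j\qtq{and}y_j(t)=2\lambda_jt+x_j.
\]

\begin{proposition}\label{P:sol}
There are real phases $\gamma_j(t)$ such that, as $t\to\infty$,
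\begin{align*}
e^{-i\gamma_j(t)}q(t,\cdot+y_j(t))&\to Q_{\lambda_j}\quad\text{in }H^1_{\mathrm{loc}},\\
e^{-i\gamma_j(t)}\phi_j(t,\cdot+y_j(t))&\to m_{Q_{\lambda_j}}\quad\text{in }L^2 .
\end{align*}
\end{proposition}

\begin{proof}
By Lemmas~\ref{L:eig} and~\ref{L:tail},
\begin{equation}\label{key}
(x-y_j(t)+ia)\phi_j(t)=-iq(t)+U(t)\eta,\qquad\eta\perp\phi_j .
\end{equation}
Translate all functions by $y_j(t)$. The family $\phi_j(t)$ is then tight in $L^2$, by \eqref{key}. It is bounded in $H^1$, because $L_{q(t)}\phi_j(t)=\lambda_j\phi_j(t)$. So any sequence of times tending to infinity has a subsequence along which $\phi_j(t)\to\phi_*$ in $L^2$ and $q(t)\wto q_*$.

Apply \eqref{vel} with $F$ equal to $1$ near $\lambda_j$ and zero on the rest of the spectrum. We find that the translates of $U(t)\eta$ and $U(t)(m-\phi_j)$ tend to zero in $L^2_{\mathrm{loc}}$. By Lemma~\ref{L:E},
\[
m_{q_*}=\phi_*,\qquad L_{q_*}\phi_*=\lambda_j\phi_*,\qquad(x+ia)\phi_*=-iq_* .
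\]
Lemma~\ref{L:rigid} gives $q_*=e^{i\gamma}Q_{\lambda_j}$. The convergence holds in $H^1_{\mathrm{loc}}$, because in $Dq=m_q-q\sigma_+$ both terms converge in $L^2_{\mathrm{loc}}$. To finish, let $\gamma_j(t)$ be the argument of $\langle\phi_j(t,\cdot+y_j(t)),m_{Q_{\lambda_j}}\rangle$.
\end{proof}

\section{The radiation}\label{S:5}

The operator $L-D$ is not even relatively compact. At negative energies, however, it behaves like a trace-class perturbation.

\begin{lemma}\label{L:HS}
Let $q\in\E$, $L=L_q$, and $\alpha<\beta<\beta'<0$. The operators
\[
C_+\bar q\,\one_{\le\beta}(D),\qquad\one_{>\beta}(D)\one_{\le\alpha}(L),\qquad C_+\bar q\,\one_{\le\alpha}(L),\qquad\one_{\ge\beta}(L)\one_{\le\alpha}(D)
\]
are Hilbert--Schmidt, and $\one_{[\beta,\beta']}(L)\one_{\le\alpha}(D)$ is trace class.
\end{lemma}

\begin{proof}
The squared Hilbert--Schmidt norm of the first operator is at most a constant times $\int_{\xi\le\beta}|\xi||\hat q(\xi)|^2\,d\xi\le\|q'\|^2/|\beta|$.

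For the others, suppose that $B_1\ge\beta$ and $B_2\le\alpha$ are self-adjoint, $Y$ is bounded, and $B_1Y-YB_2=Z$. Then $Y=\int_0^\infty e^{-\tau B_1}Ze^{\tau B_2}\,d\tau$, so $Y$ belongs to every Schatten class that contains $Z$.

Let $\Pi=\one_{>\beta}(D)$. Take $B_1=\Pi L\Pi$ on the range of $\Pi$; this is at least $\beta$ because $V_q\ge0$. Take $B_2=L$ on the range of $\one_{\le\alpha}(L)$, and $Y=\Pi$. Then $Z=-\Pi V_q(1-\Pi)$ is Hilbert--Schmidt. This treats the second operator. The third is handled by inserting $1=\Pi+(1-\Pi)$.

For the last two, take $Y=\one_I(L)$ with $I=[\beta,\infty)$ or $[\beta,\beta']$, and let $B_1$ and $B_2$ be the restrictions of $L$ and $D$ to the ranges of $\one_I(L)$ and $\one_{\le\alpha}(D)$. Then $Z=\one_I(L)qC_+\cdot C_+\bar q\,\one_{\le\alpha}(D)$. The second factor is Hilbert--Schmidt, and so is the first when $I=[\beta,\beta']$.
\end{proof}

The next proposition is the main dispersive estimate. Its proof adapts the trace-class method of Rosenblum and Pearson \cite[\S XI.3]{RS3}, with bounds that are uniform in the Stark field.

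\begin{proposition}\label{P:wave}
For every $h\in L^2_-$, the following limits exist and agree:
\[
\lim_{t\to\infty}U(t)^*e^{it\Delta}h=\lim_{s\to\infty}e^{isL}e^{-isD}h=:\Omega h .
\]
\end{proposition}

\begin{proof}
By density we may assume $\hat h\in C_c^\infty((-\infty,-3\delta))$ for some $\delta>0$. Fix a smooth $0\le\chi\le1$ that equals $1$ on $(-\infty,-2\delta]$ and $0$ on $[-\delta,\infty)$. Let $\Pi=\one_{\le-3\delta}(D)$. For $t\ge1$, put $\eps=\frac1{2t}$, $U=U(t)$, and $\Omega_t=U^*e^{it\Delta}$. For $s\geq0$, define
\begin{gather*}
h_s=e^{-is(D+\eps x)}h=e^{-i\eps sx+i\eps s^2/2}\,h(x-s),\\
\Psi_s=e^{it\Delta}h_s=e^{-i\eps sx}e^{it\Delta}h.
\end{gather*}
Note that $h_s=\Pi h_s$. For $f\in L^2$ we have $|\langle h_s,f\rangle|\le M_f(s):=\int|h(x-s)f(x)|\,dx$. The function $M_f$ does not depend on $t$, and
\begin{equation}\label{Ros}
\|M_f\|_{L^2(ds)}\le\|h\|_{L^1}\|f\| .
\end{equation}

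We study the quantity
\[
G(s)=\langle U\chi(L)h_s,\Psi_s\rangle=\langle e^{is(L+\eps x)}\chi(L)h_s,\Omega_th\rangle,
\]
where the equality is \eqref{U2}. By Lemma~\ref{L:HS}, $(1-\chi(L))\Pi$ is compact, so $(1-\chi(L))h_s\to0$ as $s\to\infty$. By \eqref{U4} with $\xi=\eps s$, we have $e^{is(L+\eps x)}h_s\to\Omega_th$. Thus $G(s)\to\|h\|^2$ as $s\to\infty$.

Since $\Pi q_0\in L^2$ and $\langle h_s,q_0\rangle=\langle h_s,\Pi q_0\rangle$, Lemmas~\ref{L:chi} and~\ref{L:HS} give
\[
x\chi(L)h_s=\langle h_s,f_0\rangle q_0+\chi(L)xh_s+K_2h_s,
\]
where $f_0\in L^2$ and the trace-class operator $K_2$ do not depend on $s$ or $t$. Now differentiate $G$ and apply Lemma~\ref{L:tail} to $\phi=\chi(L)h_s$:
\begin{align*}
G'(s)&=-i\langle U\chi(L)(D+\eps x)h_s,\Psi_s\rangle+i\eps\langle xU\chi(L)h_s,\Psi_s\rangle\\
&=i\langle(K_1+\eps K_2)h_s,\Omega_th_s\rangle+i\eps\langle h_s,f_0\rangle\langle q(t),\Psi_s\rangle .
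\end{align*}
Here $K_1=\chi(L)V\Pi$ is trace class, again by Lemma~\ref{L:HS}.

Write $K_1=\sum\tau_n|b_n\rangle\langle a_n|$ with unit vectors $a_n,b_n$ and $\sum|\tau_n|<\infty$. Applying \eqref{Ros} with $f=\Omega_t^*b_n$, we obtain
\[
\int_S^\infty|\langle K_1h_s,\Omega_th_s\rangle|\,ds\le\|h\|_{L^1}\sum_n|\tau_n|\,\|M_{a_n}\|_{L^2(S,\infty)}=:\kappa(S).
\]
The function $\kappa$ does not depend on $t$, and $\kappa(S)\to0$ as $S\to\infty$. In the same way, $K_2$ contributes $O(\eps)$. By Plancherel,
\[
\int_\R|\langle q(t),\Psi_s\rangle|^2\,ds=\tfrac{2\pi}\eps\big\|\ol{q(t)}e^{it\Delta}h\big\|^2\lesssim\eps^{-1},
\]
so the last term of $G'$ contributes $O(\eps^{1/2})$. Altogether,
\[
\big\|\Omega_th-e^{iS(L+\eps x)}\chi(L)h_S\big\|^2\le2\|h\|^2-2\Re G(S)\le2\kappa(S)+O(\eps^{\frac12}).
\]
For fixed $S$, the vector $e^{iS(L+\eps x)}\chi(L)h_S$ converges to $e^{iSL}\chi(L)e^{-iSD}h$ as $t\to\infty$. Hence both this last family and $\Omega_th$ are Cauchy, with the same limit. Finally, $\chi(L)$ may be removed because $(1-\chi(L))\Pi$ is compact.
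\end{proof}

By Proposition~\ref{P:spec} and \eqref{U1},
\begin{equation}\label{split}
m_{q(t)}=m^\ell(t)+\sum_j\phi_j(t)+m^r(t),
\end{equation}
where $m^\ell(t)=U(t)\one_{<0}(L)m$ and $m^r(t)=U(t)\one_{>1}(L)m$.

\begin{proposition}\label{P:rad}
There exists $h\in L^2_-$ with $d\mu=|\hat h(\xi)|^2\,d\xi$ on $(-\infty,0)$ such that
\[
\|m^\ell(t)-e^{it\Delta}h\|\to0\qtq{as}t\to\infty.
\]
\end{proposition}

\begin{proof}
The map $\Omega$ is an isometry on $L^2_-$ that intertwines $D$ and $L$. By Proposition~\ref{P:wave}, it suffices to show that its range contains $f=\one_{\le-3\delta}(L)m$ for every $\delta>0$. This vector lies in the absolutely continuous subspace of $L$, by Proposition~\ref{P:spec}.

We use Pearson's theorem \cite[Theorem XI.7]{RS3}: if $A$ and $B$ are self-adjoint, $\mathcal J$ is bounded, and $A\mathcal J-\mathcal JB$ is trace class, then $e^{isA}\mathcal Je^{-isB}$ converges strongly, as $s\to\infty$, on the absolutely continuous subspace of $B$. With $\chi$ as above, take $\mathcal J=\chi(D)\chi(L)$. Then $D\mathcal J-\mathcal JL=-\chi(D)V\chi(L)$ is trace class by Lemma~\ref{L:HS}. So $e^{isD}\chi(D)e^{-isL}f$ converges to some $k\in L^2_-$. Since $(1-\chi(D))\one_{\le-3\delta}(L)$ is compact and $e^{-isL}f\wto0$, we may drop $\chi(D)$. Hence $f=\Omega k$.
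\end{proof}

Let $\tilde m^\ell$ be the function $m^\ell$ for the solution $\tilde q$ of Lemma~\ref{L:sym}. That lemma gives $\tilde m^\ell(t)=-\mathcal Rm^r(t)$. In particular, $|m^r(t,x)|=|\tilde m^\ell(t,2t-x)|$ and
\begin{equation}\label{refl}
[\bar q\,m^r](t,x)=-\big[\bar{\tilde q}\,\tilde m^\ell\big](t,2t-x).
\end{equation}
For $k\in L^2_-$, the function $[e^{it\Delta}k](2t-x)$ is the free wave with data $k(-x)\in L^2_+$. Thus Proposition~\ref{P:rad}, applied to $q$ and to $\tilde q$, shows that
\begin{equation}\label{prad0}
p^{\mathrm{rad}}:=\bar q\,(m^\ell+m^r)=\ol{q(t)}\,e^{it\Delta}h+\bb(t)\,e^{-it\omega(D)}h^r+o(1)\quad\text{in }L^2,
\end{equation}
with $\bb$ slow and $h^r\in L^2_+$. Moreover, $m^\ell(t)$ and $m^r(t)$ tend to zero in $L^2(I)$, uniformly over unit intervals $I$.

\section{Soliton resolution}\label{S:6}

We first take $t\to+\infty$. For a finite $N\le J$, put $\eps_N^2=\sum_{j>N}\|\phi_j\|^2$. We write $f\approx g$ in a given norm if $\limsup_{t\to\infty}\|f-g\|\lesssim\eps_N$, with a constant independent of $N$. Let
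\[
\sigma_j=|Q_j|^2-1\qtq{and}r=\sigma-\sum_{j\le N}\sigma_j .
\]

\begin{lemma}\label{L:hydro}
We have $r\approx\Sigma p^{\mathrm{rad}}$ in $H^1$, and
\[
\bar qq'\approx\sum_{j\le N}\ol{Q_j}Q_j'+i\big(p^{\mathrm{rad}}-C_+\Sigma p^{\mathrm{rad}}\big)\quad\text{in }L^2 .
\]
\end{lemma}

\begin{proof}
We first show that $r\approx0$ in $L^\infty$. Take $t_n\to\infty$ and $z_n\in\R$, and pass to a subsequence. If $z_n-y_j(t_n)$ is bounded for some $j\le N$, then $r(t_n,z_n)\to0$ by Proposition~\ref{P:sol}. Otherwise, we may assume that all these differences diverge and that $q(t_n,\cdot+z_n)\wto q_*$. In \eqref{split}, the translates of $m^\ell$, $m^r$, and $\phi_1,\dots,\phi_N$ then tend weakly to zero. So $E(q_*)\le\eps_N^2$, and \eqref{coer} gives $\limsup|r(t_n,z_n)|\lesssim\eps_N$.

Next, put $p=\bar qm_q$. The definition of $m_q$ gives the exact identities
\begin{equation}\label{exact}
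\bar qq'=i(p-\sigma_+-\sigma\sigma_+)\qtq{and}(\partial-\HH)\sigma=\sigma\HH\sigma-2\Im p,
\end{equation}
the second being twice the real part of the first. Each $Q_j$ satisfies the same identities, with $p_j=\ol{Q_j}m_{Q_j}$. By \eqref{split} and Proposition~\ref{P:sol}, $p\approx\sum_{j\le N}p_j+p^{\mathrm{rad}}$ in $L^2$.

For $T=\HH$ or $T=C_+$, write
\[
\sigma\,T\sigma-\sum_{j\le N}\sigma_jT\sigma_j=r\,T\sigma+\sum_{j\le N}\sigma_j\,T(\sigma-\sigma_j).
\]
The first term is $\approx0$ in $L^2$. The others tend to zero in $L^2$, because $\sigma-\sigma_j$, translated by $y_j(t)$, tends weakly to zero in $H^1$. Subtracting the identities for the $Q_j$ from \eqref{exact} gives $(\partial-\HH)r\approx-2\Im p^{\mathrm{rad}}$ in $L^2$, and then both claims.
\end{proof}

It remains to identify the factor $\ol{q(t)}$ in \eqref{prad0}. The background keeps its initial phase, apart from a shift produced by the radiation that has passed through it.

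\begin{proposition}\label{P:phase}
For $\lambda<0$, let $\Phi(\lambda)=\int_{-\infty}^\lambda\frac{|\hat h(\xi)|^2}{\xi(\xi-1)}\,d\xi$. Then for all $0<2\delta<M$,
\[
\lim_{T\to\infty}\frac1T\int_{-MT}^{-2\delta T}\big|q(T,x)-e^{-i\Phi(x/2T)}q_0(x)\big|\,dx=0 .
\]
\end{proposition}

\begin{proof}
Let $\Lambda_t=(-\infty,-\delta t]$, $u=e^{it\Delta}h$, and $z=(1-D)^{-1}u$. We claim that in $L^2(\Lambda_t)$,
\begin{equation}\label{left}
m_{q(t)}=u+o(1)\qtq{and}\sigma_+=-q\bar z+o(1).
\end{equation}
The first formula follows from \eqref{vel} and Proposition~\ref{P:rad}. For the second, use Lemma~\ref{L:hydro} and let $N\to\infty$. Each soliton leaves $\Lambda_t$, so $\sigma_+=C_+\Sigma p^{\mathrm{rad}}+o(1)$ there. By \eqref{Sigma+} and Lemma~\ref{L:slow}, the first term in \eqref{prad0} contributes $-q\bar z$. The second contributes a bounded multiple of a free wave with positive frequencies, which is $o(1)$ on $\Lambda_t$ by \eqref{Fr}.

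Fix $\eta>0$. In the definitions of $u$, $z$, and $\Phi$, replace $h$ by a function within distance $\eta$ whose Fourier transform lies in $C_c^\infty((-\infty,0))$. This changes $\Phi$ by $O(\eta)$ on $(-\infty,-\delta]$, and the new $\Phi$ extends smoothly to $\R$. Below, $\Phi$ stands for $\Phi(x/2t)$, and $O_r(\eta)$ denotes a term whose $L^r(\Lambda_t)$ norm has upper limit $\lesssim\eta$ as $t\to\infty$.

Write \eqref{CCM} as
\[
\partial_tq=Y'+Z,\qquad Y=iq'-2q\sigma_+,\qquad Z=2q'\sigma_+.
\]
From \eqref{left} and $q'=i(m_q-q\sigma_+)$, we obtain
\begin{gather*}
q'=i(u+q^2\bar z)+O_2(\eta),\qquad Y=-u+q^2\bar z+O_2(\eta),\\
Z=-2iq\,u\bar z-2iq^3\bar z^2+O_1(\eta).
\end{gather*}
By \eqref{Fr}, $2u\bar z=\partial_t\Phi+o(1)$ in $L^1$. Also, $\|\partial_x\Phi\|\lesssim_\eta t^{-1/2}$. Hence $\psi=e^{i\Phi}q$ satisfies
\begin{equation}\label{psi}
\partial_t\psi=(e^{i\Phi}Y)'+\tilde Z,\qquad\tilde Z=-2ie^{i\Phi}q^3\bar z^2+O_1(\eta),
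\end{equation}
and $\psi(0)=q_0$ on $x<0$. The norms $\|Y\|$ and $\|\tilde Z\|_{L^1}$ are locally integrable on $[0,\infty)$.

The leading terms of $\psi'$, $e^{i\Phi}Y$, and $\tilde Z$ are all of the form $\bb f$ with $\bb$ slow. Here $f=u$ or $\bar z$, measured in $L^2$, or $f=\bar z^2$, measured in $L^1$. In each case the frequencies of $f$ lie in a fixed compact set not containing $0$. So $f=k*f$ for some $k\in\Sw$ with $\int k=0$. For $\varphi\in L^1$, put $\varphi_\ell=\ell^{-1}\varphi(\cdot/\ell)$. By \eqref{slow0}, in the respective norms,
\begin{equation}\label{osc}
\|\varphi_\ell*(\bb f)\|\lesssim_\eta\|\varphi_\ell*k\|_{L^1}+t^{-\frac12}\to0\qtq{as}\ell,t\to\infty .
\end{equation}

Now fix $\varphi\in C_c^\infty((-1,1))$ with $\int\varphi=1$. Let $\ell=\sqrt T$ and $I=[-MT,-2\delta T]$. For large $T$, the $\ell$-neighborhood of $I$ lies in $\Lambda_t$ for all $t\le T$. By \eqref{psi}, Cauchy--Schwarz, and \eqref{osc},
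\begin{align*}
\|\varphi_\ell*(\psi(T)-q_0)\|_{L^1(I)}&\lesssim\int_0^T\Big(\|(\varphi')_\ell*(e^{i\Phi}Y)\|_{L^2(I)}+\|\varphi_\ell*\tilde Z\|_{L^1(I)}\Big)\,dt\\
&\lesssim(\eta+o(1))\,T.
\end{align*}
To remove the mollifier, let $\varrho=\one_{(0,\infty)}-\int_{-\infty}^x\varphi$, which is supported in $[-1,1]$. For any $f\in H^1_{\mathrm{loc}}$ we have $f-\varphi_\ell*f=\ell\,\varrho_\ell*f'$, and so
\[
\|f-\varphi_\ell*f\|_{L^1(I)}\lesssim T\,\|\varrho_\ell*f'\|_{L^2(I)}.
\]
For $f=\psi(T)$, this is $\lesssim(\eta+o(1))T$ by \eqref{osc}. For $f=q_0$, it is $o(T)$ because $\hat\varrho$ vanishes at infinity. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
Part (i) is Proposition~\ref{P:sol}.

\emph{Part} (ii). By Propositions~\ref{P:rad} and~\ref{P:phase}, together with \eqref{Fr},
\[
\bar q\,m^\ell=\ol{q_0}\,e^{it\Delta}g^\ell+o(1)\quad\text{in }L^2,\qtq{where}g^\ell=e^{i\Phi(D)}h\in L^2_-.
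\]
Let $\tilde g^\ell$ be the corresponding profile for $\tilde q$, whose initial data is $w_0(-x)$. Define
\[
g^+(x)=g^\ell(x)-\tilde g^\ell(-x).
\]
Then \eqref{refl} gives $p^{\mathrm{rad}}=p^{\mathrm{lin}}+o(1)$ in $L^2$. As $\|g^+\|^2=\mu(\R\setminus(0,1))$, Proposition~\ref{P:spec} gives \eqref{trace}. By Lemma~\ref{L:hydro} and \eqref{Sigma},
\begin{equation}\label{final}
\sigma\approx\sum_{j\le N}\sigma_j+2\Re v\ \text{ in }H^1\qtq{and}\bar qq'\approx\sum_{j\le N}\ol{Q_j}Q_j'+v'\ \text{ in }L^2 .
\end{equation}
By \eqref{Sigma+} and Lemma~\ref{L:slow}, $v'$ and $\Re v$ tend to zero in $L^2(I)$, uniformly over unit intervals $I$. Since $\Re v$ is bounded in $H^1$, it tends to zero in $L^\infty$. If $J<\infty$, take $N=J$. Otherwise, let $N=N(t)$ increase sufficiently slowly. This proves (ii).

\emph{Part} (iii). Fix $N$ and put $q_a=e^v\prod_{j\le N}Q_j$. The solitons separate and $v$ disperses in the sense just described. So the right sides in \eqref{final} equal $|q_a|^2-1$ and $\bar q_aq_a'$, respectively, up to $o(1)$ in the same norms. Thus
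\[
|q|^2\approx|q_a|^2\ \text{ in }H^1\qtq{and}\bar qq'\approx\bar q_aq_a'\ \text{ in }L^2 .
\]
Let $I=[y_j(t)-1,y_j(t)+1]$ if some $\lambda_j=\frac12$, and let $I=\emptyset$ otherwise. We have $\min|Q_\lambda|=|2\lambda-1|$, and the eigenvalues do not accumulate at $\frac12$. So there is a constant $c>0$, independent of $N$, such that $|q_a|\ge c$ off $I$ for large $t$.

For $N$ large we may therefore write $q/q_a=e^{\alpha+i\Theta}$ off $I$, with $\alpha$ and $\Theta$ real. Since
\[
2\alpha=\log\frac{|q|^2}{|q_a|^2}\qtq{and}\alpha'+i\Theta'=\frac{\bar qq'}{|q|^2}-\frac{\bar q_aq_a'}{|q_a|^2},
\]
we have $\alpha\approx0$ in $H^1(\R\setminus I)$ and $\Theta'\approx0$ in $L^2(\R\setminus I)$. Hence $q-e^{i\Theta}q_a=q(1-e^{-\alpha})\approx0$ in $H^1(\R\setminus I)$.

On $I$, part (i) gives $q=e^{i\gamma(t)}q_a+o(1)$ in $H^1(I)$ for some real $\gamma(t)$. Choose the branches of $\Theta$ so that $\Theta=\gamma(t)+o(1)$ at both endpoints of $I$, and interpolate linearly across $I$. Then $q\approx e^{i\Theta}q_a$ in $H^1(\R)$ and $\Theta'\approx0$ in $L^2(\R)$. Choosing $N(t)$ as before proves (iii).

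\emph{Negative times.} The function $\ol{q(-t,-x)}$ also solves \eqref{CCM}. The map $f\mapsto\ol{f(-x)}$ commutes with real Fourier multipliers and fixes each $Q_\lambda$. It preserves $\mu$, sends $w_0$ to $\ol{w_0(-x)}$, and sends $x_j$ to $-x_j$, by the formula in Lemma~\ref{L:eig}. Applying the result for $t\to+\infty$ to this solution gives the theorem for $t\to-\infty$, with the same $\lambda_j$ and $x_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
(i) By \eqref{vel}, $\int F(\frac x{2t})|m_{q(t)}|^2\,dx\to\int F\,d\mu$ for bounded continuous $F$. For a traveling wave, the left side tends to $F(c/2)E(q_0)$. So $\mu$ is concentrated at $c/2$. If $E(q_0)=0$, then $q_0$ is constant by \eqref{coer}. Otherwise, $c/2$ is an eigenvalue in $(0,1)$ by Proposition~\ref{P:spec}, and Theorem~\ref{T}(i) identifies $q_0$.

(ii) As $q_0\to q_*$, we have $m_{q_0}\to m_{q_*}$ in $L^2$ and $V_{q_0}\to V_{q_*}$ strongly. So the spectral measures converge against bounded continuous functions. In $(0,1)$ they are purely atomic, and an atom at $\lambda$ has mass exactly $2\pi\lambda(1-\lambda)$. Hence a small interval around each eigenvalue of $L_{q_*}$ eventually contains exactly one eigenvalue of $L_{q_0}$, and the remaining mass tends to zero. The claim follows from Theorem~\ref{T} and \eqref{trace}.
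\end{proof}

\end{document}
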